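\documentclass[a4paper,12pt,reqno]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage[left=2.5cm,right=2.5cm,bottom=3cm,top=3cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\diff}{\,\mathrm{d}}
\newcommand{\dd}{\sqrt{-1}\partial\bar{\partial}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\mathrm{tr}}

\begin{document}

\title[Optimal integrability for potentials of nef classes]{Optimal integrability for potentials of nef classes on Calabi-Yau manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every nef $(1,1)$-class on a compact Calabi-Yau manifold contains a closed positive current with zero Lelong numbers, and we extend this to nef adjoint classes on compact K\"ahler klt pairs. The result is optimal: Tosatti's conjecture that the potentials can be chosen bounded fails on quartic K3 surfaces.
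\end{abstract}

\maketitle

\section{Introduction}
\subsection{Background and motivation}
Yau's theorem \cite{Y} places a Ricci-flat metric in each K\"ahler class of a Calabi-Yau manifold. A basic problem is to describe these metrics when the class approaches the boundary of the K\"ahler cone (see e.g. \cite{To1,To2}), and the first thing to control is the size of their potentials.

Let $(X,\omega_X)$ be a compact connected K\"ahler manifold of dimension $n\ge2$. Let $\theta$ be a smooth closed real $(1,1)$-form whose class is nef, that is, $[\theta+t\omega_X]$ is a K\"ahler class for every $t>0$. We call $X$ Calabi-Yau if $c_1(X)=0$ in $H^2(X,\mathbb R)$. In that case we write the Ricci-flat metrics in these classes as
\begin{equation}\label{eq-ray}
\omega_t=\theta+t\omega_X+\dd\varphi_t,\qquad \sup_X\varphi_t=0,\qquad 0<t\le1.
\end{equation}
By \cite{BEGZ,GPTW}, $\varphi_t$ stays within a bounded distance of the largest nonpositive $(\theta+t\omega_X)$-psh function. Estimating $\varphi_t$ therefore amounts to finding the least singular closed positive current $\theta+\dd\varphi$ in $[\theta]$. On a general K\"ahler manifold, a nef class may contain no positive current other than integration along a divisor \cite[Example 1.7]{DPS}. On a Calabi-Yau manifold one expects much more. In decreasing order of strength, one may ask for a positive current such that
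\begin{itemize}
\item[(S)] $\varphi$ is smooth;
\item[(B)] $\varphi$ is bounded;
\item[(L)] all Lelong numbers of $\varphi$ vanish, or equivalently \cite{Sk}, $e^{-p\varphi}\in L^1(X)$ for all $p>0$.
\end{itemize}

For rational classes, all three properties follow from semiampleness, so they belong to the circle of problems around abundance. For irrational classes there are no sections to work with, and Filip and Tosatti \cite{FT1} showed that (S) fails on K3 surfaces. Their examples are eigenclasses of automorphisms, which still have continuous potentials \cite{Ca}. Tosatti \cite{To2} conjectured that (B) holds for all nef classes on K3 surfaces. Filip and Tosatti \cite{FT2} proved it, with continuous potentials, on the boundary of the ample cone of a projective K3 surface of Picard rank at least three without $(-2)$-curves.

On K3 surfaces, (L) can be obtained from intersection theory. In higher dimensions it has been studied on hyperk\"ahler manifolds in connection with the SYZ conjecture \cite{V}. Its analogue for nef canonical classes is a hypothesis in the extension and nonvanishing theorems of \cite{GM,LP}; see also \cite{La}. For an arbitrary nef class on a Calabi-Yau manifold, the only general bound known to us is the H\"ormander-Tian inequality \cite{T}, which gives the integrability of $e^{-p\varphi}$ for small $p$.

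\subsection{Main results}
We decide both remaining questions: (L) always holds, and (B) is false.

\begin{thm}\label{thm-cy}
Let $(X,\omega_X)$ be a compact Calabi-Yau manifold and let $[\theta]\in H^{1,1}(X,\mathbb R)$ be nef. Then the Ricci-flat potentials in \eqref{eq-ray} satisfy
\begin{equation}\label{eq-main}
\sup_{0<t\le1}\int_X e^{-p\varphi_t}\omega_X^n<\infty\qquad\text{for every }p>0.
\end{equation}
In particular, every weak limit of $\omega_t$ as $t\to0$ is a closed positive current in $[\theta]$ whose Lelong numbers all vanish.
\end{thm}

No stronger integrability holds in general, and there is no universal rate for the growth of $\Vert\varphi_t\Vert_{L^\infty}$.

\begin{thm}\label{thm-k3}
Let $\Gamma_1:[0,\infty)\to[0,\infty)$ be continuous with $\Gamma_1(x)/x\to\infty$ as $x\to\infty$, and let $\Gamma_2:(0,1]\to(0,\infty)$ be any function. There exist a smooth quartic surface $X\subset\mathbb P^3$, a K\"ahler metric $\omega_X$, and a smooth closed real $(1,1)$-form $\theta$ with nef class and $\int_X\theta^2=0$, such that:
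\begin{itemize}
\item[(1)] every $\theta$-psh function $\varphi$ satisfies $\int_Xe^{\Gamma_1(|\varphi|)}\omega_X^2=\infty$, and in particular is unbounded;
\item[(2)] the potentials in \eqref{eq-ray} satisfy $\limsup_{t\to0}\Vert\varphi_t\Vert_{L^\infty}/\Gamma_2(t)=\infty$.
\end{itemize}
\end{thm}

The proof of Theorem \ref{thm-cy} needs only a lower bound on the Ricci curvature, and it tolerates klt singularities. Let $(Y,\omega_Y)$ be a connected normal compact K\"ahler space. A Bott-Chern class $\alpha\in H^{1,1}_{BC}(Y)$ is nef if $\alpha+t[\omega_Y]$ has a smooth semipositive representative for every $t>0$. By a log resolution $\pi:X\to Y$ we mean one for which $-F$ is $\pi$-ample for some effective exceptional divisor $F$, as in Hironaka's construction. Chern classes are normalized so that Ricci forms represent $c_1$.

\begin{thm}\label{thm-klt}
Let $D$ be an effective $\mathbb Q$-divisor on $Y$ such that $(Y,D)$ is klt, and let $\pi:X\to Y$ be a log resolution. Let $\alpha\in H^{1,1}_{BC}(Y)$ be nef. Assume that for some $\lambda\ge0$ the class $\lambda\alpha-c_1(K_Y+D)$ has a smooth semipositive representative. Then $\pi^*\alpha$ contains a closed positive current whose Lelong numbers all vanish.
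\end{thm}

Taking $\lambda=0$ or $\lambda=1$ gives

\begin{cor}\label{cor}
Property {\rm(L)} holds, after pulling back to a log resolution, for:
\begin{itemize}
\item[(a)] every nef class on a compact K\"ahler klt pair with $c_1(K_Y+D)=0$;
\item[(b)] every nef class on a compact K\"ahler manifold whose anticanonical bundle is Hermitian semipositive;
\item[(c)] the class $c_1(K_Y+D)$ of a compact K\"ahler klt pair, whenever it is nef.
\end{itemize}
\end{cor}

For rational classes these conclusions also follow from abundance wherever it is known, and we claim no priority in those cases. Theorems \ref{thm-cy} and \ref{thm-klt} allow arbitrary real classes of any numerical dimension, and their proofs use no pluricanonical sections.

\subsection{About the proof}
We start from an idea of W. Zhang and Y. Zhang \cite{ZZ}, which refines the auxiliary equation method of \cite{GPSS,GPTW}. To estimate a level set $E$ of the Green function, of normalized volume $m$, they solve the Monge-Amp\`ere equation with density $\mathbf 1_E/m$. Under a $q$-Nash entropy bound the solution has size $O(m^{-1/q})$, uniformly even when the class collapses, while its complex Hessian on $E$ has size at least $m^{-1/n}$. As $q>n$, a small multiple of the solution is a strong barrier on $E$. We apply this barrier to level sets of potentials. It shows that a potential with bounded Monge-Amp\`ere density cannot have a well of definite depth and small volume.

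In Section \ref{sect-int} we consider an $\omega$-psh function $v$ of small $L^1$ norm, and solve a second auxiliary equation, weighted on the level set $\{v\le-2L\}$. If this set is too large, the solution has a well of depth comparable to $L$. Its density may be as large as $e^{CL}$, so the barrier does not apply directly. We therefore join the solution to $0$ by one of Chen's approximate geodesics \cite{Ch} and stop at time $1/L$. Under a Ricci lower bound, this divides both the depth and the bound for the logarithm of the density by $L$, while the well keeps its small volume. The barrier now gives a contradiction. Theorem \ref{thm-cy} follows by taking for $v$ the difference of two Ricci-flat potentials. The density bound along the path is a pointwise counterpart of the convexity of the K-energy \cite{Ch,BB}, and we prove it by the Bochner formula.

Section \ref{sect-klt} extends the argument to klt pairs. Section \ref{sect-k3} is independent of the others. It proves Theorem \ref{thm-k3} by a Baire category argument, based on the fact that nefness is not open in families (compare \cite{Le}).

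\section{Small $L^1$ norm implies high exponential integrability}\label{sect-int}
For a K\"ahler metric $\omega$ on $X$, put $\omega_u=\omega+\dd u$ and $\mu_\omega=\omega^n/\int_X\omega^n$. Fix $q>n$. As in \cite{GPSS,ZZ}, let $\mathcal V(A,q,K)$ be the set of K\"ahler metrics with
\[
\int_X\omega\wedge\omega_X^{n-1}\le A,\qquad \int_X\log^q\Big(1+\frac{\mu_\omega}{\omega_X^n}\Big)\diff\mu_\omega\le K.
\]
This section is devoted to the following estimate.

\begin{thm}\label{thm-int}
Given $A,K,p>0$ and $\lambda\ge0$, there is $\eta=\eta(X,\omega_X,A,q,K,\lambda,p)>0$ with the following property. If $\omega\in\mathcal V(A,q,K)$ satisfies $\Ric(\omega)\ge-\lambda\omega$, and $v$ is a smooth $\omega$-psh function with $\int_X|v|\diff\mu_\omega\le\eta$, then
\[
\int_Xe^{-pv}\diff\mu_\omega\le2e^{2p}.
\]
\end{thm}

For a single metric $\omega$, a bound of this kind follows from the semicontinuity theorem of Demailly and Koll\'ar \cite{DK}. Estimates in degenerating families, such as \cite{Li}, concern one small exponent. Here $p$ is arbitrary, and $\eta$ stays fixed as $[\omega]$ degenerates.

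We recall two facts of Bedford-Taylor theory (see \cite{GZ}), in the generality needed for Section \ref{sect-klt}. Let $\omega$ be a closed positive current with bounded local potentials, such that $\omega^n$ has an almost everywhere positive density. An inequality between two $\omega$-psh functions which holds almost everywhere holds everywhere.
\begin{itemize}
\item[(F1)] For bounded $\omega$-psh functions $u,w$ one has $\int_{\{u<w\}}\omega_w^n\le\int_{\{u<w\}}\omega_u^n$. Consequently, if $\beta>0$, if $\nu$ has an almost everywhere positive density, and if $\omega_w^n\ge e^{\beta w}\nu$ and $\omega_u^n\le e^{\beta u}\nu$, then $w\le u$.
\item[(F2)] Let $u_k$ be uniformly bounded psh functions converging to $u$ in $L^1_{loc}$. If $(\dd u_k)^n\ge f_k\diff V$ and $0\le f_k\to f$ almost everywhere, then $(\dd u)^n\ge f\diff V$.
\end{itemize}
For (F2), note that $(\sup_{l\ge k}u_l)^*$ decreases to $u$ and has Monge-Amp\`ere measure at least $(\inf_{l\ge k}f_l)\diff V$.

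\subsection{Proof of Theorem \ref{thm-int}}
\subsection*{Step 1: A barrier for sets of small volume}
The following lemma restates the estimate of \cite{ZZ}.

\begin{lem}\label{lem-barrier}
There is $B=B(X,\omega_X,A,q,K)$ such that, for every $\omega\in\mathcal V(A,q,K)$ and every Borel set $E$ with $m=\mu_\omega(E)>0$, some $\omega$-psh function $\rho$ satisfies
\[
\omega_\rho^n\ge m^{-1}\mathbf 1_E\,\omega^n,\qquad -Bm^{-1/q}\le\rho\le0.
\]
\end{lem}
\begin{proof}
Choose smooth functions $0<h_k\le1$ tending to $\mathbf 1_E$ almost everywhere, and put $m_k=\int_Xh_k\diff\mu_\omega$. By Yau's theorem we can solve
\[
\omega_{\rho_k}^n=m_k^{-1}h_k\,\omega^n,\qquad\sup_X\rho_k=0.
\]
By \cite[Lemma 3.3]{ZZ}, applied as in the proof of \cite[Theorem 3.1]{ZZ}, the oscillation of $\rho_k$ is at most $Bm_k^{-1/q}$. Take an $L^1$ limit of a subsequence and use (F2).
\end{proof}

The usual comparison argument turns this barrier into a stability statement.

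\begin{lem}\label{lem-stab}
Given $\Lambda\ge1$ and $\kappa>0$, there is $m_0=m_0(n,q,B,\Lambda,\kappa)>0$ such that, for every $\omega\in\mathcal V(A,q,K)$, every bounded $\omega$-psh function $\psi$ and every $a\in\mathbb R$:
\begin{itemize}
\item[(1)] if $\mu_\omega(\psi>a)\le m_0$, then $\psi\le a+\kappa$;
\item[(2)] if $\mu_\omega(\psi<a)\le m_0$ and $\omega_\psi^n\le\Lambda\omega^n$, then $\psi\ge a-\kappa$.
\end{itemize}
\end{lem}
\begin{proof}
Let $E$ be the level set in question. We may assume $m=\mu_\omega(E)>0$. Take $\rho$ from Lemma \ref{lem-barrier} and put $\tilde\rho=\delta\rho$, where $\delta=2(2\Lambda m)^{1/n}$. Since $q>n$, we can choose $m_0$ so that $\delta\le1$ and $\delta Bm^{-1/q}\le\kappa$. Then $\tilde\rho$ is $\omega$-psh, and
\[
-\kappa\le\tilde\rho\le0,\qquad \omega_{\tilde\rho}^n\ge\delta^n\omega_\rho^n\ge2^{n+1}\Lambda\mathbf 1_E\,\omega^n.
\]
In case (1), the set $E'=\{0<(\psi-a+\tilde\rho)/2\}$ lies in $E$, and (F1) gives
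\[
2\Lambda\int_{E'}\omega^n\le2^{-n}\int_{E'}\omega_{\tilde\rho}^n\le\int_{E'}\omega^n.
\]
In case (2), the set $E'=\{\psi<a+\tilde\rho\}$ lies in $E$, and (F1) gives
\[
2^{n+1}\Lambda\int_{E'}\omega^n\le\int_{E'}\omega_\psi^n\le\Lambda\int_{E'}\omega^n.
\]
In both cases $E'$ has measure zero, hence is empty.
\end{proof}

\subsection*{Step 2: Volume density along approximate geodesics}
Let $\Sigma=\{\zeta\in\mathbb C:1\le|\zeta|^2\le e\}$. Write $z=\log\zeta$ and $s=z+\bar z\in[0,1]$. Let $\vartheta$ be a K\"ahler form and $\nu$ a smooth positive volume form on $X$, and put $\Ric(\nu)=-\dd\log\nu$. We use the same letters for the pull-backs of forms to $X\times\Sigma$.

By Chen's theorem \cite{Ch} (see also \cite{Bl}), for every $\epsilon>0$ and any two smooth K\"ahler potentials for $\vartheta$, there is a smooth function $\Phi=\Phi(x,s)$ on $X\times\Sigma$ which equals these potentials at $s=0$ and $s=1$ and solves
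\begin{equation}\label{eq-geo}
\Omega:=\vartheta+\dd\Phi>0,\qquad \Omega^{n+1}=(n+1)\epsilon\,\nu\wedge\sqrt{-1}\,\mathrm dz\wedge\mathrm d\bar z.
\end{equation}
In particular $\Phi$ is convex in $s$. Let $\Omega_s$ be the restriction of $\Omega$ to the slice $X\times\{\zeta\}$. Put $f=\Omega_s^n/\nu$ and $\Delta=\tr_\Omega\dd$. Cramer's rule gives $f=\epsilon|\mathrm dz|^2_\Omega$, so that
\begin{equation}\label{eq-s}
\Delta s=0,\qquad\Delta s^2=2f/\epsilon,\qquad\Delta\Phi=n+1-\tr_\Omega\vartheta.
\end{equation}
By \eqref{eq-geo} we have $\Ric(\Omega)=\Ric(\nu)$. The Bochner formula for the nowhere vanishing holomorphic $1$-form $\mathrm dz$, together with the Cauchy-Schwarz inequality, gives $\Delta\log|\mathrm dz|_\Omega^2\ge\Ric(\Omega)(W,\overline W)$. Here $W$ is the unit $(1,0)$-vector in the direction dual to $\mathrm dz$. Hence, at any point,
\begin{equation}\label{eq-bochner}
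\Ric(\nu)\ge-\gamma\ \text{ and }\ \gamma\ge0\quad\Longrightarrow\quad\Delta\log f\ge-\tr_\Omega\gamma.
\end{equation}

\begin{lem}\label{lem-geo}
Assume $\Ric(\omega)\ge-\lambda\omega$. Let $u,w\le0$ be smooth with $\omega_u>0$ and $\omega_w>0$, and let $M,\tau\ge0$ satisfy
\begin{equation}\label{eq-geo-hyp}
\omega_u^n\le e^{\lambda u+M}\omega^n,\qquad w-\tau\le u.
\end{equation}
Then for each $s\in[0,1]$ there is an $\omega$-psh function $\psi_s$ with
\begin{equation}\label{eq-geo-con}
w-s\tau-\frac18\le\psi_s\le su,\qquad\omega_{\psi_s}^n\le e^{sM+1}\omega^n.
\end{equation}
\end{lem}
\begin{proof}
Solve \eqref{eq-geo} with $\vartheta=\omega$, $\nu=\omega^n$ and boundary values $0$ and $u$. Put $\psi_s=\Phi(\cdot,s)$. Convexity gives $\psi_s\le su$. If $\epsilon\omega^n<\omega_w^n$, then $w-s\tau-s(1-s)/2$ is a strict subsolution of \eqref{eq-geo} which lies below $\Phi$ on the boundary. The maximum principle gives the lower bound in \eqref{eq-geo-con}. In particular $\Phi$ is bounded below independently of small $\epsilon$.

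Now let
\[
H=\log f-\lambda\Phi-sM-s(1-s).
\]
Then $H\le0$ on the boundary by \eqref{eq-geo-hyp}. From \eqref{eq-s}, and \eqref{eq-bochner} with $\gamma=\lambda\omega$, we get
\[
\Delta H\ge2f/\epsilon-\lambda(n+1).
\]
Where $H>0$ we have $f\ge e^{\lambda\inf\Phi}$. For small $\epsilon$ this forces $\Delta H>0$ there, so $H$ has no positive maximum. Thus $H\le0$. Since $\Phi\le0$, we conclude that $f\le e^{sM+1}$.
\end{proof}

\subsection*{Step 3: An auxiliary equation on the sublevel sets of $v$}
Set
\[
\beta=\max\{\lambda,\ 17n,\ 8(p+1)\},\qquad\Lambda=e^{\beta+1}.
\]
Take $m_0$ from Lemma \ref{lem-stab} with $\kappa=1/32$, and put $\eta=m_0/32$. Then $\mu_\omega(|v|>1/32)\le m_0$, so Lemma \ref{lem-stab}(1) gives $v\le1/16$. It suffices to prove the theorem for $v-1/16$. After renaming this function $v$, we have
\begin{equation}\label{eq-v}
v\le0,\qquad\mu_\omega(v<-1/8)\le m_0.
\end{equation}

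Fix a smooth function $h_0:\mathbb R\to[0,1]$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For $L\ge1$ put $h=h_0(-v/L)$, so that $v+Lh\le0$. By the theorem of Aubin and Yau \cite{A,Y} we can solve
\begin{equation}\label{eq-aux}
\omega_u^n=e^{\beta(u+Lh)}\omega^n.
\end{equation}
The function $0$ is a supersolution, so $u\le0$ by (F1). As $\beta\ge\lambda$, it follows that
\[
\omega_u^n\le e^{\lambda u+\beta L}\omega^n.
\]
Next put $w=\frac78v$. Then $\omega_w\ge\omega/8$, and
\[
w-\frac L4+Lh=\frac78(v+Lh)+\frac{Lh}8-\frac L4\le-\frac L8.
\]
Since $\beta\ge17n$, we have $e^{-\beta L/8}\le8^{-n}$. Hence $w-L/4$ is a subsolution of \eqref{eq-aux}, and $w-L/4\le u$. We have verified \eqref{eq-geo-hyp} with $M=\beta L$ and $\tau=L/4$.

\subsection*{Step 4: Completion of the proof}
Apply Lemma \ref{lem-geo} at time $s=1/L$. It yields an $\omega$-psh function $\psi$ with
\[
v-\frac38\le\psi\le\frac uL,\qquad\omega_\psi^n\le\Lambda\omega^n.
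\]
Note that $\Lambda$ does not depend on $L$. The set $\{\psi<-1/2\}$ lies in $\{v<-1/8\}$. By \eqref{eq-v} and Lemma \ref{lem-stab}(2) we get $\psi\ge-3/4$, and so $u\ge-3L/4$. Integrating \eqref{eq-aux} now gives
\[
1=\int_Xe^{\beta(u+Lh)}\diff\mu_\omega\ge e^{\beta L/4}\mu_\omega(v\le-2L).
\]
Thus $\mu_\omega(v\le-x)\le e^{-\beta x/8}\le e^{-(p+1)x}$ for all $x\ge2$, and
\[
\int_Xe^{-pv}\diff\mu_\omega\le e^{2p}+p\int_2^\infty e^{-x}\diff x\le2e^{2p}.
\]
This proves Theorem \ref{thm-int}.\qed

\subsection{Proof of Theorem \ref{thm-cy}}
The probability measure $\nu=\mu_{\omega_t}$ does not depend on $t$. So all the metrics $\omega_t$ lie in one class $\mathcal V(A,q,K)$. Fix $p$, and let $\eta$ be given by Theorem \ref{thm-int} with $\lambda=0$.

Suppose that $\int_Xe^{-p\varphi_{t_k}}\diff\nu\to\infty$ along a sequence $t_k$. The potentials are uniformly bounded for $t$ in a compact subset of $(0,1]$, so we may assume that $t_k$ decreases to $0$. By compactness of normalized $(\theta+\omega_X)$-psh functions, we may also assume that $\varphi_{t_k}$ converges in $L^1$. Fix $l$ so large that $v_k=\varphi_{t_k}-\varphi_{t_l}$ satisfies $\int_X|v_k|\diff\nu\le\eta$ for all $k\ge l$. We have
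\begin{equation}\label{eq-diff}
\omega_{t_l}+\dd v_k=\omega_{t_k}+(t_l-t_k)\omega_X>0.
\end{equation}
Theorem \ref{thm-int}, applied to $\omega_{t_l}$ and $v_k$, gives
\[
\int_Xe^{-p\varphi_{t_k}}\diff\nu\le2e^{2p}\exp\big(p\Vert\varphi_{t_l}\Vert_{L^\infty}\big)\qquad\text{for all }k\ge l.
\]
This contradiction proves \eqref{eq-main}. By Fatou's lemma, every $L^1$ limit $\varphi$ of the $\varphi_t$ has $e^{-p\varphi}\in L^1$ for all $p$. Hence its Lelong numbers vanish.\qed

\section{Vanishing of Lelong numbers on klt pairs}\label{sect-klt}
Steps 3 and 4 above, and the proof of Lemma \ref{lem-stab}, are valid for bounded potentials. To prove Theorem \ref{thm-klt} we must extend Lemmas \ref{lem-barrier} and \ref{lem-geo} to singular metrics. We use Tsuji's barrier \cite{Ts} and a device of P\u aun \cite{P}, followed by a cutoff argument in the spirit of \cite{CCH}.

\subsection{Proof of Theorem \ref{thm-klt}}
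\subsection*{Step 1: Singular metrics with a Ricci lower bound}
Write $K_X=\pi^*(K_Y+D)+\sum a_iE_i$, where $\sum E_i$ has simple normal crossings and contains the exceptional locus. Then $a_i>-1$, and $a_i>0$ only if $E_i$ lies in the support of $F$. Let $\sigma_i$ be a defining section of $E_i$, with $|\sigma_i|\le1$, and let $X^\circ=X\setminus\bigcup E_i$. Fix a K\"ahler form $\omega_X$. Let $\chi=\pi^*\omega_Y$, and let $\theta$ be the pull-back of a smooth representative of $\alpha$.

By the hypothesis and the $\partial\bar\partial$-lemma, there is a smooth positive volume form $\mathrm dV$ such that $\nu_0=\prod|\sigma_i|^{2a_i}\diff V$ is a probability measure with $\Ric(\nu_0)\ge-\lambda\theta$ on $X^\circ$. Fix $r>1$ with $\prod_{a_i<0}|\sigma_i|^{2a_i}\in L^r$.

In a semipositive class of positive volume, Monge-Amp\`ere equations with $L^r$ density have bounded solutions, with or without an exponential factor \cite[Theorems 2.1 and 4.1]{EGZ}. So for $0<t\le1$ there is a bounded function $\varphi_t$ with
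\[
\omega_t=\theta+t\chi+\dd\varphi_t\ge0,\qquad\mu_{\omega_t}=e^{\lambda\varphi_t}\nu_0.
\]
If $\lambda=0$, we normalize $\sup\varphi_t=0$. If $\lambda>0$, then $\int e^{\lambda\varphi_t}\diff\nu_0=1$ gives $\sup\varphi_t\ge0\ge\int\varphi_t\diff\nu_0$. In either case $\sup\varphi_t$ is uniformly bounded, by compactness of normalized quasi-psh functions. Therefore the densities of $\mu_{\omega_t}$ are uniformly bounded in $L^r$.

\begin{lem}\label{lem-sing}
For $\omega=\omega_t$, the following hold.
\begin{itemize}
\item[(1)] The conclusion of Lemma \ref{lem-barrier} holds, with $B$ independent of $t$.
\item[(2)] Let $u,w\le0$ be bounded $\omega$-psh functions satisfying \eqref{eq-geo-hyp}, such that $\omega_u^n$ has an almost everywhere positive density. Then for each $s\in[0,1]$ some $\omega$-psh function $\psi_s$ satisfies \eqref{eq-geo-con}.
\end{itemize}
\end{lem}

The proof is given in Subsection \ref{sub-sing}.

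\subsection*{Step 2: Completion of the proof}
Equation \eqref{eq-aux} has a bounded solution by \cite{EGZ}. With Lemma \ref{lem-sing} in hand, the proof of Theorem \ref{thm-int} applies to $\omega_t$ and to all bounded $\omega_t$-psh functions $v$, with $\eta$ independent of $t$.

Choose $t_k\downarrow0$ such that $\varphi_{t_k}$ converges to a $\theta$-psh function $\varphi$, almost everywhere and in every $L^d$ with $d<\infty$. Given $p$, H\"older's inequality provides $l$ with $\int|\varphi_{t_k}-\varphi_{t_l}|\diff\mu_{\omega_{t_l}}\le\eta$ for all $k\ge l$. These differences are $\omega_{t_l}$-psh, as in \eqref{eq-diff}. Since $\varphi_{t_l}$ is bounded, Fatou's lemma gives $\int e^{-p\varphi}\diff\nu_0<\infty$.

This holds for every $p$. A small negative power of the density of $\nu_0$ is integrable, so H\"older's inequality gives $e^{-p\varphi}\in L^1(X,\omega_X^n)$ for every $p$. Thus $\theta+\dd\varphi$ has zero Lelong numbers.\qed

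\subsection{Proof of Lemma \ref{lem-sing}}\label{sub-sing}
Fix $t$. Unless stated otherwise, constants below may depend on $t,u,w,M,\tau$. They never depend on the parameters $j$ and $R$ introduced below. We pass to subsequences in $j$ without changing notation.

As $\alpha$ is nef, we can write $\omega=\vartheta+\dd\phi$ with $\phi$ bounded, where $\vartheta=\theta+t\chi+\dd f_t\ge\frac t2\chi$ and $f_t$ is the pull-back of a smooth function on $Y$. Let $\nu=(\int_X\vartheta^n)e^{\lambda f_t}\nu_0$ and $\phi=\varphi_t-f_t$. Then
\[
\omega^n=e^{\lambda\phi}\nu,\qquad\Ric(\nu)\ge-\lambda\vartheta\ \text{ on }X^\circ.
\]
Since $\vartheta$ is pulled back from $Y$ and $F$ is exceptional, we have $\int_F\vartheta^{n-1}=0$.

Let $\sigma_F$ define $F$. As $-F$ is $\pi$-ample, we can choose a Hermitian metric with $|\sigma_F|\le1$ and constants $c,c_1,c_2>0$ such that the functions
\[
\ell=c_1\log|\sigma_F|^2-1,\qquad\ell'=\ell+c_2\sum_i\log|\sigma_i|^2
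\]
satisfy $\vartheta+\dd\ell\ge c\,\omega_X$ off $F$ and $\vartheta+\dd\ell'\ge c\,\omega_X$ on $X^\circ$.

\subsection*{Step I: Smoothing the endpoints}
Put $\phi^0=\phi$ and $\phi^1=\phi+u$; for part (1), take $u=0$ and $M=0$. Choose $\lambda'>\lambda$ with $(\lambda'-\lambda)|\phi^k|\le1/2$ for $k=0,1$. Then
\[
(\vartheta+\dd\phi^k)^n=g^ke^{\lambda'\phi^k}\nu,\qquad0<g^k\le e^{kM+1/2}\ \text{ almost everywhere}.
\]
Let $\vartheta_j=\vartheta+\omega_X/j$. Define $\nu_j$ by replacing each $|\sigma_i|^2$ in $\nu$ by $|\sigma_i|^2+1/j$. Choose smooth functions $0<g_j^k\le e^{kM+1/2}$ tending to $g^k$ almost everywhere, and solve
\[
(\vartheta_j+\dd\phi_j^k)^n=g_j^ke^{\lambda'\phi_j^k}\nu_j.
\]
The densities of $g_j^k\nu_j$ converge in $L^r$. So $\sup\phi_j^k$ is bounded, as in Step 1. Since $\vartheta_j\ge0$, the uniform estimate of \cite{BEGZ,GPTW} then bounds $\Vert\phi_j^k\Vert_{L^\infty}$. By (F2) and equality of total masses, any $L^1$ limit of $\phi^k_j$ solves the same equation as $\phi^k$. Hence $\phi_j^k\to\phi^k$ in $L^1$ by (F1), and we may assume convergence almost everywhere.

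The normalized volume densities of $\vartheta_j+\dd\phi_j^0$ converge to that of $\omega$, almost everywhere and in $L^r$. For large $j$ these metrics therefore lie in $\mathcal V(A,q,K)$, with $A$ and $K$ independent of $t$. Applying Lemma \ref{lem-barrier} to them and passing to the limit by (F2) proves part (1).

The functions $\phi^k-\phi_j^k$ are $(\vartheta_j+\dd\phi_j^k)$-psh and tend to $0$ in measure. Lemma \ref{lem-stab}(1), with $a=\kappa$ arbitrarily small, gives
\begin{equation}\label{eq-onesided}
\phi^k\le\phi_j^k+e_j\quad(k=0,1),\qquad\text{for constants }e_j\to0.
\end{equation}

\subsection*{Step II: The limit path}
Let $\Phi=\Phi_j$ solve \eqref{eq-geo} for $\vartheta_j$ and $\nu_j$, with boundary values $\phi_j^0,\phi_j^1$ and with $\epsilon=\epsilon_j\le1/j$. We keep the notation $\Omega,\Omega_s,f,\Delta$. Fix $A_0\ge1+\sup_j\Vert\phi_j^0-\phi_j^1\Vert_{L^\infty}$. We choose $\epsilon_j$ so small that the three functions
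\begin{gather*}
\phi_j^0-(A_0-1)s-s(1-s),\qquad\phi_j^1-(A_0-1)(1-s)-s(1-s),\\
\phi+w-s\tau-e_j-s(1-s)/j
\end{gather*}
are strict subsolutions. For the third this is possible because $\vartheta_j+\dd(\phi+w)\ge\omega_X/j$. All three lie below $\Phi$ on the boundary, the third by \eqref{eq-onesided}. Comparison and convexity give
\begin{gather}
\max\{\phi_j^0-A_0s,\ \phi_j^1-A_0(1-s)\}\le\Phi\le(1-s)\phi_j^0+s\phi_j^1,\label{eq-lip}\\
\Phi\ge\phi+w-s\tau-e_j-1/j.\notag
\end{gather}
So $\Phi$ is uniformly bounded and $A_0$-Lipschitz in $s$. We may assume that $\Phi_j(\cdot,s)\to\phi+\psi_s$ in $L^1(X)$ for every $s$. Here $\psi_s$ is $\omega$-psh, it is $A_0$-Lipschitz in $s$, and $w-s\tau\le\psi_s\le su$. It remains to bound $\omega_{\psi_s}^n$.

\subsection*{Step III: A rough density bound}
Let $P_j=\sum_{a_i>0}a_i\log(|\sigma_i|^2+1/j)$, so that $C\ell\le P_j\le C$. Each function $\log(|\sigma_i|^2+1/j)$ is $C\omega_X$-psh. Hence \eqref{eq-bochner} applies with $\gamma=C\omega_X+\dd P_j$, and gives
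\[
\Delta(\log f+P_j)\ge-C\tr_\Omega\omega_X.
\]
Off $F$ we also have $\Delta(\ell-\Phi)\ge c\,\tr_\Omega\omega_X-(n+1)$. So for a large constant $A_1$, the function
\[
H_1=\log f+P_j+A_1(\ell-\Phi)+s^2
\]
satisfies $\Delta H_1\ge2f/\epsilon_j-A_1(n+1)$ off $F$. It tends to $-\infty$ along $F$. At its maximum, whether interior or on the boundary, we have $f\le C$. Therefore $H_1\le C$, which gives
\begin{equation}\label{eq-rough}
\log f\le C|\ell|.
\end{equation}

\subsection*{Step IV: An energy bound near the exceptional locus}
We claim that, for every $R\ge1$,
\begin{equation}\label{eq-energy}
\limsup_{j\to\infty}\int_{\{\ell>-R\}\times\Sigma}\sqrt{-1}\,\partial\ell\wedge\bar\partial\ell\wedge\Omega^n\le C.
\end{equation}
Extend $\Phi$ to $X\times\mathbb C^*$ as $\phi_j^0-A_0s$ for $s\le0$, and as $\phi_j^1-A_0(1-s)$ for $s\ge1$. By \eqref{eq-lip} the extension is $\vartheta_j$-psh. It differs from $A_0(2\log(1+|\zeta|^2)-s)$ by a uniformly bounded function. So $\Omega$ extends to a closed positive current on $X\times\mathbb P^1$, with a uniformly bounded potential relative to $\vartheta_j+2A_0\omega_{FS}$.

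Off $F$ we have $\dd\ell=-\Theta$, where $\Theta$ is a smooth closed form on $X$ cohomologous to a multiple of $F$. Apply Stokes' theorem on $X\times\mathbb P^1$ to smooth convex approximations of $\frac12(x+R)_+^2$, composed with $\ell$. This bounds the integral in \eqref{eq-energy} by
\[
\int_{X\times\mathbb P^1}(\ell+R)_+\Theta\wedge\Omega^n=\int_{X\times\mathbb P^1}\max\{\ell,-R\}\,\Theta\wedge\Omega^n+R\int_{X\times\mathbb P^1}\Theta\wedge\Omega^n.
\]
The first term on the right is at most $C\int|\ell|\,\omega_X\wedge\Omega^n$, which is bounded by the Chern-Levine-Nirenberg inequality. The second is a fixed multiple of $R\int_F\vartheta_j^{n-1}$, and tends to $0$ as $j\to\infty$. This proves \eqref{eq-energy}.

\subsection*{Step V: The precise density bound in the mean}
Fix $0<\delta<\lambda'-\lambda$ so small that $e^{-\delta\ell'}\prod_{a_i<0}|\sigma_i|^{2a_i}$ is integrable. Let
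\[
H=\log f-\lambda'\Phi-sM-\frac12+\delta\big(\ell'-s(1-s)\big).
\]
Then $H<0$ at $s=0,1$. Fix $R\ge1$. By \eqref{eq-rough}, on the set $Z=\{H>0,\ \ell\ge-2R\}$ we have $H\le CR$ and $\delta\ell'\ge-CR$. So $Z$ lies over a compact subset of $X^\circ$ which is independent of $j$. On that subset $\Ric(\nu_j)\ge-\lambda\vartheta_j-c\delta\omega_X$ for large $j$. Moreover $f\ge C^{-1}$ on $Z$. By \eqref{eq-s} and \eqref{eq-bochner}, for large $j$,
\[
\Delta H\ge2\delta f/\epsilon_j-\lambda'(n+1)\ge\delta f/\epsilon_j\qquad\text{on }Z.
\]
Let $\xi=\min\{1,(2+\ell/R)_+\}$. Integration by parts on $X\times\Sigma$ gives
\[
\int\xi^2H_+\Delta H\,\Omega^{n+1}\le\int H_+^2|\partial\xi|_\Omega^2\,\Omega^{n+1}.
\]
We use \eqref{eq-geo} on the left and $H_+\le CR$ on the right. For large $j$ this yields
\[
\delta\int_0^1\!\int_{\{\ell\ge-R\}}H_+\,\Omega_s^n\diff s\le C\int_{\{-2R<\ell<-R\}\times\Sigma}\sqrt{-1}\,\partial\ell\wedge\bar\partial\ell\wedge\Omega^n.
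\]
The left side increases with $R$. Add the inequalities for $R,2R,\dots,2^{N-1}R$, use \eqref{eq-energy}, and divide by $N$. Letting first $j\to\infty$ and then $N\to\infty$, we obtain
\[
\lim_{j\to\infty}\int_0^1\!\int_{\{\ell\ge-R\}}H_+\,\Omega_s^n\diff s=0\qquad\text{for every }R.
\]
The Chern-Levine-Nirenberg inequality also gives $\int_{\{\ell<-R\}}\Omega_s^n\le C/R$. Hence $\int_{\{H>\delta\}}\Omega_s^n$ tends to $0$ in $L^1(0,1)$. Along a subsequence, for almost every $s$, we therefore have
\begin{equation}\label{eq-almost}
\Omega_s^n\le\exp\Big(\lambda'\Phi_j+sM+\frac12+\delta(2-\ell')\Big)\nu_j+\varsigma_j,
\end{equation}
where the $\varsigma_j$ are positive measures whose masses tend to $0$.

\subsection*{Step VI: Passing to the limit}
Fix such an $s$. Write $U_j=\Phi_j(\cdot,s)$ and $U=\phi+\psi_s$. The first term on the right of \eqref{eq-almost} is dominated by a fixed integrable density, and $U_j\to U$ in $L^1$. So we can choose $\kappa_j\downarrow0$ such that $\int_{\{U_j\le U-\kappa_j\}}\Omega_s^n\to0$.

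Put $\tilde U_j=\max\{U_j,U-\kappa_j\}$. The measures $(\vartheta_j+\dd\tilde U_j)^n$ and $\Omega_s^n$ have the same mass and agree on $\{U_j>U-\kappa_j\}$. So their difference tends to $0$ in total variation. By Hartogs' lemma and quasi-continuity, $\tilde U_j\to U$ in capacity. It follows that $\Omega_s^n\to\omega_{\psi_s}^n$ weakly, and \eqref{eq-almost} gives
\[
\omega_{\psi_s}^n\le\exp\Big(\lambda'(\phi+\psi_s)+sM+\frac12+\delta(2-\ell')\Big)\nu.
\]
This extends to every $s$, since $\psi_s$ is Lipschitz in $s$ for the uniform norm. The path $\psi_s$ was fixed in Step II, before $\delta$ was chosen, so we may let $\delta\to0$. Finally $\psi_s\le0$ and $\lambda'\phi\le\lambda\phi+1/2$, whence $\omega_{\psi_s}^n\le e^{sM+1}\omega^n$. This proves Lemma \ref{lem-sing}.\qed

\section{Nef classes with unbounded potentials on K3 surfaces}\label{sect-k3}
We show that, among the isotropic $(1,1)$-classes in a local family of quartic surfaces, a residual set satisfies Theorem \ref{thm-k3}. The facts about K3 surfaces used here can be found in \cite{H}.

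\subsection{Proof of Theorem \ref{thm-k3}}
\subsection*{Step 1: The parameter space}
Let $(X_b)_{b\in\mathcal B}$ be the local universal deformation of a smooth quartic surface together with its hyperplane class $H$. We take $\mathcal B$ to be a small ball. Then all fibers are smooth quartics, and they carry K\"ahler forms $\omega_b\in H$ depending smoothly on $b$. Identify their second integral cohomology with the K3 lattice $\mathbb L$, which is even and unimodular of signature $(3,19)$.

Let $P_b\subset\mathbb L_{\mathbb R}$ be the oriented plane spanned by the real and imaginary parts of a holomorphic $2$-form on $X_b$. Thus $H^{1,1}(X_b,\mathbb R)=P_b^\perp$. By the local Torelli theorem, $b\mapsto P_b$ identifies $\mathcal B$ with an open set of oriented positive planes in $H^\perp$. The space
\[
\mathcal M=\{(b,\alpha):\ \alpha\in P_b^\perp,\ \alpha^2=0,\ \alpha\cdot H=1\}
\]
is a sphere bundle over $\mathcal B$, hence a Baire space. Let $\theta_{b,\alpha}$ be the $\omega_b$-harmonic representative of $\alpha$. It is a real $(1,1)$-form depending smoothly on $(b,\alpha)$.

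For $b$ outside a countable union of proper analytic subsets, $X_b$ has Picard rank one. It then has no $(-2)$-curve, so its K\"ahler cone is the whole positive cone. Therefore $\alpha$ is nef on $X_b$ for a residual set of $(b,\alpha)\in\mathcal M$.

\subsection*{Step 2: Classes that are not nef are dense}
Fix $(b,\alpha)\in\mathcal M$. We first find $\delta_k\in\mathbb L$ with
\begin{equation}\label{eq-roots}
\delta_k^2=-2,\qquad d_k:=\delta_k\cdot H\to+\infty,\qquad x_k:=\delta_k/d_k\to\alpha.
\end{equation}
A smooth rational quadric with a rational point has its rational points dense in its real points. So it is enough to do this with $\alpha$ replaced by $e/(e\cdot H)$, where $e\in\mathbb L$ is primitive and isotropic with $e\cdot H>0$. Such a vector lies in a hyperbolic plane which is an orthogonal summand of $\mathbb L$. The complement is even and unimodular of signature $(2,18)$, so it contains a vector $\delta$ with $\delta^2=-2$. The vectors $\delta+ke$ have the required properties.

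The planes $W_k=\langle H,x_k\rangle$ converge to $\langle H,\alpha\rangle$, which is nondegenerate and orthogonal to $P_b$. So the orthogonal projections of $P_b$ to $W_k^\perp$ converge to $P_b$. For large $k$ they are of the form $P_{b_k}$, with $b_k\to b$. On $X_{b_k}$ the class $\delta_k$ is integral of type $(1,1)$, with square $-2$ and positive degree. By Riemann-Roch it is effective.

Since $x_k^2=-2/d_k^2<0$ and $H^2=4$, the equation
\[
(x_k+yH)^2=x_k^2+2y+4y^2=0
\]
has a positive root $y_k$, and $y_k\to0$. Put $\alpha_k=(x_k+y_kH)/(1+4y_k)$. Then $(b_k,\alpha_k)\in\mathcal M$ converges to $(b,\alpha)$, and
\[
(x_k+y_kH)\cdot x_k=x_k^2+y_k=-y_k-4y_k^2<0.
\]
Thus $\alpha_k\cdot\delta_k<0$, and $\alpha_k$ is not nef on $X_{b_k}$.

\subsection*{Step 3: Bounds on potentials are closed conditions}
For a positive integer $N$, let $\mathcal F_N$ be the set of $(b,\alpha)$ for which some $\theta_{b,\alpha}$-psh function $\varphi$ satisfies
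\[
\int_{X_b}e^{\Gamma_1(|\varphi|)}\omega_b^2\le N.
\]
Let $\mathcal F'_N$ be the set of $(b,\alpha)$ such that, for every $t\in(0,1/N]$, some $(\theta_{b,\alpha}+t\omega_b)$-psh function $\varphi$ satisfies $|\varphi|\le N\Gamma_2(t)$.

We check that these sets are closed. Let $(b_k,\alpha_k)\in\mathcal F_N$ tend to $(b,\alpha)$, with corresponding functions $\varphi_k$. Cover $X_b$ by finitely many holomorphic product charts of the family. In each chart, the functions $\varphi_k+C|z|^2$ are psh and bounded in $L^1$. So a subsequence converges in $L^1_{loc}$ and almost everywhere in every chart. The transition maps on $X_{b_k}$ converge smoothly to those on $X_b$, so the local limits patch to a $\theta_{b,\alpha}$-psh function. By Fatou's lemma it satisfies the same integral bound. The same argument, for each fixed $t$, applies to $\mathcal F_N'$.

\subsection*{Step 4: Completion of the proof}
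By Demailly's regularization theorem \cite{De}, a class containing a closed positive current with zero Lelong numbers is nef. If $(b,\alpha)\in\mathcal F_N$, then $e^{-p\varphi}$ is integrable for every $p$, because $\Gamma_1$ is superlinear. So $\alpha$ is nef. If $(b,\alpha)\in\mathcal F_N'$, then $\alpha+tH$ is nef for all small $t>0$, and again $\alpha$ is nef.

By Steps 2 and 3, all the sets $\mathcal F_N$ and $\mathcal F_N'$ are therefore nowhere dense. By Step 1 and Baire's theorem, there is a pair $(b,\alpha)$ outside their union with $\alpha$ nef on $X_b$. The triple $(X_b,\omega_b,\theta_{b,\alpha})$ satisfies (1) and (2).\qed

\begin{rem}[Sharpness and scope]\label{rem-opt}
\leavevmode
\begin{itemize}
\item[(1)] Theorem \ref{thm-cy} is optimal in every dimension $n\ge2$. Take the product of the surface in Theorem \ref{thm-k3} with a complex torus, and pull back $\theta$. Every potential of a positive current in this class is constant along the torus, so it comes from the surface.
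\item[(2)] In Theorem \ref{thm-klt}, semipositivity of $\lambda\alpha-c_1(K_Y+D)$ cannot be weakened to nefness. The ruled surface of \cite[Example 1.7]{DPS} has a nef curve $C$ with $-K_Y\equiv2C$, and the only closed positive current in the class of $C$ is integration along $C$.
\item[(3)] The classes in Theorem \ref{thm-k3} are isotropic classes on surfaces of Picard rank one, so they lie outside the real N\'eron-Severi space. We do not decide whether (B) holds for all nef classes in that space, which is the setting of \cite{FT2}.
\end{itemize}
\end{rem}

\end{document}
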